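# The optimal uniform bound for the representation growth of arithmetic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aizenbud and Avni proved that an arithmetic lattice of $\mathbb Q$-rank at least two has $O(n^C)$ irreducible representations of dimension at most $n$, for an absolute constant $C$. The best exponent known so far is $2+\epsilon$. We prove the optimal bound $O(n\log n)$, and show that the growth exponent is less than $1$ outside type $A_2$. We also show that the exponent is exactly $3/4$ for $\mathrm{Sp}_4(\mathbb Z)$, exactly $2/3$ for $\mathrm{SL}_4(\mathbb Z)$, and at most $1/2+O(1/n)$ for $\mathrm{SL}_n(\mathbb Z)$.

## 1. Introduction

For a group $\Gamma$, let $R_n(\Gamma)$ count the irreducible complex representations of dimension at most $n$ (continuous ones if $\Gamma$ is profinite). The growth exponent
$$\alpha(\Gamma)=\limsup_{n\to\infty} \frac{\log R_n(\Gamma)}{\log n}$$
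is the abscissa of convergence of $\zeta_\Gamma(s)=\sum_\tau(\dim\tau)^{-s}$.

Let $\Phi$ be an irreducible root system of rank $r$, with $\kappa$ positive roots and Coxeter number $h=2\kappa/r$. Consider $S$-arithmetic subgroups of simply connected, absolutely almost simple groups of type $\Phi$ over number fields. Avni, Klopsch, Onn and Voll proved that all such groups with finite congruence kernel have the same exponent $\alpha_\Phi$. Moreover,
$$\alpha_\Phi=\alpha\Big(\prod_pG(\mathbb Z_p)\Big),\tag{1}$$
where $G$ is the simply connected Chevalley group of type $\Phi$ [AKOV3, Theorems 1.1, 1.4, 1.5].

### Previous results

Aizenbud and Avni [AA, Theorem B] proved that $\alpha_\Phi$ is bounded independently of $\Phi$, originally by $746$. After improvements by Kapon [Ka] and Glazer–Hendel [GH], the best known bound is
$$\alpha_\Phi\le2.$$
It is due to Budur [Bu] in type $A$ and to Herbig–Schwarz–Seaton [HSS] in general. They also prove $\alpha(K)<2$ for compact open subgroups $K$ of semisimple $p$-adic groups. These bounds come from representation varieties of surfaces of genus $g\geq2$, which control $\zeta(2g-2)$, so that method stops at $2$.

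The known exact values are $\alpha_{A_1}=2$ [LL] and $\alpha_{A_2}=1$ [AKOV1]. In type $A_2$ one has $R_n\asymp n\log n$ [AKOV2, Corollary B]. Always $\alpha_\Phi\ge1/15$ [LL]. Zordan [Z] found the local exponent $\alpha(\mathrm{SL}_4(\mathbb Z_p))=1/2$ for odd $p$.

### New results

**Theorem 1.**

(a) If $\Phi\ne A_1,A_2$, then $\alpha_\Phi<1$.

(b) $\alpha_{B_2}=3/4$ and $\alpha_{A_3}=2/3$.

(c) For $n\ge5$, $\displaystyle\alpha(\mathrm{SL}_n(\mathbb Z))=\alpha_{A_{n-1}}\le\frac12+\frac1n+\frac1{2n-2}$.

This gives the optimal form of [AA, Theorem B].

**Corollary 2.** Let $G$ be an affine group scheme of finite type over $\mathbb Z$ whose generic fiber is connected, simply connected, almost $\mathbb Q$-simple and of $\mathbb Q$-rank at least two. Then
$$R_n(G(\mathbb Z))=O(n\log n).$$
This order is attained by $\mathrm{SL}_3(\mathbb Z)$. Unless the absolutely simple factors have type $A_2$, one has $R_n(G(\mathbb Z))=O(n^{1-\epsilon})$ for some $\epsilon>0$ depending only on their type.

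**Theorem 3.** Let $K$ be a compact open subgroup of an absolutely almost simple group of type $\Phi\neq A_1$ over a finite extension of $\mathbb Q_p$. Then $\alpha(K)<1$. In type $A_{n-1}$, $\alpha(K)\le\frac12+\frac1n$. In types $B_2$ and $A_3$, $\alpha(K)=\frac12$.

### Method

We bound $\alpha_\Phi$ using the pole orders of the volume form and of the minors of $\operatorname{ad}x$ along the boundary of a compactification of the Lie algebra. This viewpoint follows the height integrals of [CT] and the orbit-method integrals of [J, AKOV1]. The main work, in §§2–5, is to compare these pole orders. We conjugate the generic element into a Borel subalgebra and use Kostant's cascade [Ko] to choose coordinates there. Sections 6–8 deduce the theorems.

## 2. Pole orders

In §§2–5, $\Bbbk$ is an algebraically closed field of characteristic zero and $G$ is a connected simple $\Bbbk$-group of type $\Phi$. Its Lie algebra $\mathfrak g$ has dimension $N$ and a nonzero invariant symmetric form $\langle\,,\rangle$. We write $\doteq$ for equality up to a factor in $\Bbbk^\times$, and $t^+=\max(t,0)$.

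Let $Y$ be a smooth projective $G$-variety containing $\mathfrak g$ as a dense open $G$-stable subset. Let $E\subset Y\setminus\mathfrak g$ be a prime divisor. It is $G$-stable because $G$ is connected. Put $\mathbb K=\Bbbk(\mathfrak g)$ and $\ell=-\operatorname{ord}_E$, and let $\mathcal O=\{\ell\le0\}$. We call objects defined over $\mathcal O$ *integral*. For a vector or matrix, $\ell$ is the maximum over its entries.

**Forms.** Take local coordinates $t,u_2,\dots,u_N$ at the generic point of $E=\{t=0\}$. Define $\ell$ on differential forms using the basis $d\log t,du_2,\dots,du_N$ and its exterior powers. This is the usual logarithmic norm; compare [T]. The $\mathcal O$-span of this basis equals the span of all $d\log f$. Hence
$$\ell(df)\le\ell(f),\qquad \ell(\omega\wedge\omega')\le\ell(\omega)+\ell(\omega').$$
We may pass to a finite extension of $\mathbb K$, extending $\ell$ without renormalizing. This does not change $\ell$ on forms, since ramification is tame.

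**Matrices.** Let $D(A)$ be the maximum of $\ell$ over all minors of $A$, including the empty minor $1$. If the elementary divisors of $A$ have pole orders $e_i$, then $D(A)=\sum e_i^+$. This is also the colength of $\{w\in\mathcal O^n:Aw\text{ integral}\}$, where $\mathcal O/f\mathcal O$ has length $-\ell(f)$.

The number $D(A)$ is invariant under integral changes of basis and does not increase on passing to a submatrix. For a block triangular matrix it is at least the sum of its values on the diagonal blocks.

**Invariance.** Suppose a rational map $\varphi$ from $\mathfrak g$ to an irreducible module of a subgroup of $G$ is equivariant. Then

$(*)$ every nonzero linear coordinate of $\varphi$ has pole order $\ell(\varphi)$.

Indeed, $\ell$ is $G$-invariant and the translates of one coordinate span all the others.

Let $x\in\mathfrak g(\mathbb K)$ be the generic point and $dx$ the standard volume form. Put
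$$c=\ell(x),\qquad \delta=D(\operatorname{ad}x),\qquad v=\ell(dx).$$
Thus $dx$ has a pole of order $v+1$ along $E$, and $c$ is a positive integer. Also $\delta=D(\omega_x)$, where $\omega_x(\xi,\eta)=\langle x,[\xi,\eta]\rangle$.

A nonzero adjoint orbit has dimension between $2h^\vee-2$ and $2\kappa$, where $h^\vee$ is the dual Coxeter number, and $2h^\vee-2\ge h$. Applying this to $x$ and to the reduction of $t^cx$ gives
$$(2h^\vee-2)c\le\delta\le2\kappa c.\tag{2}$$

**Theorem 4.**

(i) If $\Phi$ is neither of type $A$ nor $B_2$, then $v\le\frac32\delta-\frac23c$.

(ii) In type $A_{n-1}$, $v\le\big(\frac54+\frac1{2n}\big)\delta$.

(iii) In type $B_2$, $v\le\frac32\delta-2c$. In type $A_3$, $v\le\frac43\delta-c$.

(iv) In every type, if $c=1$ then $v+1\le(1+2/h)\delta$.

We will use the fact that $\Phi$ is a disjoint union of $h$ vector space bases, permuted by a Coxeter element [Bo, VI.1.11, Proposition 33]. In particular, a Levi subsystem $\Psi$ of corank $j$ satisfies
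$$|\Phi\setminus\Psi|\ge jh.\tag{3}$$

*Proof of (iv).* Choose a linear coordinate $x_1$ with $\ell(x_1)=1$. Then
$$dx\doteq x_1^N\,d\log x_1\wedge\bigwedge_{i>1}d(x_i/x_1).$$
Let $Z\subset\mathfrak g$ be the cone over the center of $\ell$ on $\mathbb P(\mathfrak g)$. At the generic point of this center we can choose local coordinates of which $N-\dim Z$ vanish on it. Each of those has $\ell\le-1$, so $v\le\dim Z$.

The generic point of $Z$ lies in a Jordan class. By [BK], this class has dimension $d_0+j$. Here $d_0$ is the dimension of its orbits, and $j$ is the corank of the root system $\Psi$ of the centralizer of the semisimple part. We have $\delta\ge d_0\ge h$ and $d_0\ge|\Phi\setminus\Psi|\ge jh$. Hence $v+1\le d_0+j+1\le(1+2/h)\delta$. ∎

### Passing to a Borel subalgebra

Fix a Borel subalgebra $\mathfrak b=\mathfrak t\oplus\mathfrak n$, with group $B$ and opposite unipotent group $U^-$. Extend $\ell$ to the function field of $G\times^B\mathfrak b$, which is a finite extension of $\Bbbk(\mathfrak g)$. There are finitely many such extensions of $\ell$, and $G(\Bbbk)$ has no proper subgroup of finite index. So the extension is $G$-invariant, and its center on $G/B$ is all of $G/B$. Therefore
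$$x=\operatorname{Ad}(u)y,\qquad u\in U^-(\mathcal O),\qquad y=\lambda+\sum_{\alpha>0}y_\alpha e_\alpha,$$
where $y$ is the generic point of $\mathfrak b$ and $\lambda$ is its $\mathfrak t$-component. Put
$$\nu=\ell(dy)-\ell(d\lambda),$$
where $dy$ and $d\lambda$ are the volume forms of $\mathfrak b$ and $\mathfrak t$.

**Lemma 5.** $v\le\big(\frac12+\frac1h\big)\delta+\nu$.

*Proof.* The Jacobian formula is $dx\doteq\prod_{\alpha>0}\alpha(\lambda)\,du\wedge dy$, and $\ell(du)\le0$. The product $\prod_{\alpha\in\Phi}\alpha(\lambda)$ is a minor of the triangular matrix $\operatorname{ad}y$. Thus $\sum_{\alpha\in\Phi}\ell(\alpha(\lambda))\le\delta$, and the Jacobian contributes at most $\delta/2$. Expressing $d\lambda$ in each of the $h$ bases of roots and adding gives $h\,\ell(d\lambda)\le\delta$. ∎

## 3. The cascade: proof of Theorem 4(i)

### 3.1. One step

Let $\theta$ be the highest root and $(e,\theta^\vee,f)$ its $\mathfrak{sl}_2$-triple. Write $\mathfrak g=\bigoplus_{i=-2}^2\mathfrak g_i$ for the grading by $\theta^\vee$, and put $2m=\dim\mathfrak g_1$. The form $\Omega(P,Q)=\langle f,[P,Q]\rangle$ on $\mathfrak g_1$ is symplectic. Let $\mathfrak g^\natural$ be the centralizer of the triple, so that $\mathfrak g_0=\Bbbk\theta^\vee\oplus\mathfrak g^\natural$, and let $G^\natural$ be the corresponding connected group. Put
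$$U_\theta=\exp(\mathfrak g_{-1}\oplus\mathfrak g_{-2}),\qquad \Sigma=\mathfrak g_2\oplus\mathfrak g^\natural\oplus\mathfrak g_{-1}\oplus\mathfrak g_{-2}.$$

Let $x=\sum x_i$ be any element of $\mathfrak g(\mathbb K)$ with $x_2=ae\ne0$. Applying $\exp\operatorname{ad}([f,x_1]/a)$ removes $x_1$. An element of $\exp\mathfrak g_{-2}$ then removes the $\theta^\vee$-component. We obtain a unique expression
$$x=\operatorname{Ad}(u)x',\qquad u\in U_\theta,\quad x'\in\Sigma.$$
The $\mathfrak g^\natural$-component $x^\natural$ of $x'$ is $U_\theta$-invariant and $G^\natural$-equivariant. Expanding the exponential gives
$$\langle\eta,x^\natural\rangle=\langle\eta,x\rangle+\frac{\Omega([\eta,x_1],x_1)}{2a}\qquad(\eta\in\mathfrak g^\natural).\tag{4}$$

Now assume $\ell(a)=\ell(x)$. Then $u$ is integral, so $\ell(x^\natural)\le\ell(x)$. On the space
$$W=\mathfrak g_{-2}\oplus\Bbbk\theta^\vee\oplus\mathfrak g_{-1},$$
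the form $\omega_{x'}$ is $a$ times a constant nondegenerate form. So each $\xi\in\mathfrak g^\natural\oplus\mathfrak g_1$ has a unique correction $\tilde\xi\in\xi+W(\mathcal O)$ that is $\omega_{x'}$-orthogonal to $W$. Define an alternating form on $\mathfrak g^\natural\oplus\mathfrak g_1$ by
$$S(\xi,\eta)=\omega_{x'}(\tilde\xi,\tilde\eta)=\omega_{x'}(\tilde\xi,\eta).$$
The resulting block decomposition gives
$$D(\omega_x)\ge(2m+2)\ell(a)^++D(S).\tag{5}$$
For $\xi\in\mathfrak g^\natural$ we have $\tilde\xi=\xi$, because $x'_1=0$. In particular $S$ restricts to $\omega_{x^\natural}$ on $\mathfrak g^\natural$.

### 3.2. Iteration

Repeat this construction in each simple ideal of $\mathfrak g^\natural$, with the inherited positive roots. This produces a rooted tree of simple subalgebras $\mathfrak g^{(j)}$, called Kostant's cascade. Let $b$ be its number of nodes.

At the node $j$, let $r_j$ be the rank, $\rho_j$ the sum of the ranks of its children, and $2m_j=\dim\mathfrak g^{(j)}_1$. Every positive root occurs in exactly one of the spaces $\mathfrak g^{(j)}_1\oplus\mathfrak g^{(j)}_2$. Thus
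$$\sum_j(2m_j+1)=\kappa,\qquad\sum_j(r_j-\rho_j)=r,\qquad r_j-\rho_j\ge1.$$

Starting from the generic point $x$, we obtain elements $x^{(j)}\in\mathfrak g^{(j)}(\mathbb K)$ with highest-root coefficients $a_j$. The map $x\mapsto x^{(j)}$ is dominant by (4), and it is equivariant for the group of $\mathfrak g^{(j)}$. By $(*)$ and induction,
$$\gamma_j:=\ell(a_j)=\ell(x^{(j)})\le c.$$
So (5) applies at every node, and
$$\delta_0:=\sum_j(2m_j+2)\gamma_j^+\le\min\big(\delta,(\kappa+b)c\big).\tag{6}$$

**Lemma 6.** $\nu\le\delta_0-bc$.

*Proof.* Apply the same recursion to $y$. By the equivariance in §3.1, $y^{(j)}$ is conjugate to $x^{(j)}$ by an integral element of the negative unipotent group of $\mathfrak g^{(j)}$. It therefore has highest-root coefficient $a_j$ and pole order $\gamma_j$.

Let $z_j$ be the $\mathfrak g_1^{(j)}$-component of $y^{(j)}$. By (4), $y^{(j)}$ is the projection of $y$ to $\mathfrak g^{(j)}$ plus a function of the $(a_i,z_i)$ at the strict ancestors $i$ of $j$. The change of variables is thus unitriangular:
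$$dy\doteq d\lambda\wedge\bigwedge_j(da_j\wedge dz_j).$$

Fix $j$. Let $p_i,q_i$, for $1\le i\le m_j$, be the coordinates of $z_j$ in a symplectic basis of root vectors. Let $\beta_i$ be the root belonging to $p_i$. If $j'$ is a child of $j$ and $\eta\in\mathfrak t\cap\mathfrak g^{(j')}$, then (4) reads
$$\langle\eta,y^{(j')}\rangle=\langle\eta,y^{(j)}\rangle+a_j^{-1}\sum_i\beta_i(\eta)\,p_iq_i.\tag{7}$$
The first term on the right depends only on $\lambda$ and on the coordinates at strict ancestors of $j$.

Choose a basis of $\mathfrak t\cap\mathfrak g^{(j')}$ for each child. This gives $\rho_j$ functions $f_k$ of the form (7). The corresponding matrix $(\beta_i(\eta_k))$ has rank $\rho_j$. Indeed, an element of $\mathfrak t\cap\mathfrak g^{(j)}$ that kills $\mathfrak g^{(j)}_1\neq0$ also kills $\mathfrak g^{(j)}_{-1}$, and these two spaces generate $\mathfrak g^{(j)}$.

Now $dp_i\wedge dq_i=d\log p_i\wedge d(p_iq_i)$. After renumbering, we may therefore replace $da_j\wedge dz_j$ in the wedge product, up to a constant, by
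$$a_j^{\rho_j}\,da_j\wedge\bigwedge_{i\le m_j}d\log p_i\wedge\bigwedge_{k\le\rho_j}df_k\wedge\bigwedge_{i>\rho_j}d(p_iq_i).$$
The value of $\ell$ on this form is at most
$$(2m_j+1-\rho_j)\gamma_j+\sum_{j'\text{ child of }j}r_{j'}\gamma_{j'}.$$
Summing over $j$ gives
$$\nu\le\sum_j(2m_j+2)\gamma_j+\sum_j(r_j-\rho_j-1)\gamma_j-rc\le\delta_0+(r-b)c-rc.\qquad∎$$

Lemmas 5 and 6, together with (6), give
$$\frac32\delta-v\ \ge\ \Big(1-\frac1h\Big)(\delta-\delta_0)+bc-\frac{\delta_0}h\ \ge\ \Big(b-\frac{\kappa+b}h\Big)c.$$
Outside type $A$, the size of the cascade and the last coefficient are as follows.

| Type | $b$ | $b-(\kappa+b)/h$ |
|---|---|---|
| $D_r$, $r\ge5$ odd | $r-1$ | $(r-3)/2$ |
| $E_6$ | $4$ | $2/3$ |
| all other types | $r$ | $r(1/2-1/h)$ |

Except for $B_2$, the coefficient is at least $2/3$. This proves Theorem 4(i). ∎

## 4. Type $A$: proof of Theorem 4(ii)

Here $y$ is an upper triangular $n\times n$ matrix with diagonal entries $\lambda_1,\dots,\lambda_n$. Fix $j$ and put $w=y-\lambda_j$. Let $\epsilon_1\ge\dots\ge\epsilon_n$ be the positive parts of the pole orders of the elementary divisors of $w$.

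**A bound for $\nu$.** For $1\le i<k\le n$, let $F_{ik}$ be the minor of $w$ on rows $1,\dots,i$ and columns $k-i+1,\dots,k$. Put $F_{0k}=1$. The minor $F_{ik}$ involves only entries $w_{i'k'}$ with $i'\le i$ and $k'\le k$, and the coefficient of $w_{ik}$ in it is $F_{i-1,k-1}$. So these minors are nonzero and have a triangular Jacobian. Consequently
$$dy\doteq\prod_{i=1}^{n-1}F_{in}\cdot d\lambda\wedge\bigwedge_{i<k}d\log F_{ik}.$$
Since $\ell(F_{in})\le\epsilon_1+\dots+\epsilon_i$, we obtain
$$\nu\le\sum_i(n-i)\epsilon_i=\frac{n-1}2D(w)+\frac12\sum_{i<k}(\epsilon_i-\epsilon_k).\tag{8}$$

**First bound for $\delta$.** Filter the matrix algebra by columns. Then $\operatorname{ad}y$ is block triangular with diagonal blocks $y-\lambda_j$. Hence
$$\sum_jD(y-\lambda_j)\le\delta.\tag{9}$$

**Second bound for $\delta$.** Put
$$L=M_n(\mathcal O),\qquad R=\{A\in L:[w,A]\in L\},\qquad P=\{A\in L:Aw\in L\}.$$
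The module $L/R$ has length $\delta$. The form $\operatorname{tr}(w[A,A'])$ induces on it a perfect alternating pairing with values in $\mathbb K/\mathcal O$. For $A,A'\in P$ we have $\operatorname{tr}(wAA')=\operatorname{tr}(A\cdot A'w)\in\mathcal O$. So the image of $P$ is isotropic, and $P/(P\cap R)$ has length at most $\delta/2$.

Write $w=g_1\Delta g_2$ with $g_1,g_2\in\mathrm{GL}_n(\mathcal O)$ and $\Delta$ diagonal. In terms of the $(i,k)$ entries of $g_2Ag_1$, the lattice $P$ is defined by $\ell\le-\epsilon_k$. The lattice $P\cap R=\{A\in L:Aw,wA\in L\}$ is defined by $\ell\le-\max(\epsilon_i,\epsilon_k)$. Therefore
$$\sum_{i<k}(\epsilon_i-\epsilon_k)\le\delta/2.\tag{10}$$

Insert (10) into (8), average over $j$, and use (9). This gives
$$\nu\le\Big(\frac{n-1}{2n}+\frac14\Big)\delta.$$
Lemma 5 with $h=n$ now proves Theorem 4(ii). ∎

## 5. Types $B_2$ and $A_3$: proof of Theorem 4(iii)

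Return to $\mathbb K=\Bbbk(\mathfrak g)$ and apply §3.1 to the generic point. Let $\vartheta$ be the wedge product of $d\log a$ and the differentials of the coordinates of $x'$ in $\mathfrak g^\natural\oplus\mathfrak g_{-1}\oplus\mathfrak g_{-2}$. The map $\operatorname{Lie}U_\theta\to\mathfrak g/\Sigma$ given by $\xi\mapsto[\xi,x']$ has determinant $\doteq a^{2m+1}$. Thus $dx\doteq a^{2m+2}du\wedge\vartheta$. With (5), this gives
$$v\le(2m+2)c+\ell(\vartheta),\qquad\delta\ge(2m+2)c+D(S).\tag{11}$$

In each type we will choose three principal Pfaffians $\Pi_1,\Pi_2,\Pi_3$ of $S$ and put $\pi=\max_i\ell(\Pi_i)$. Their squares are minors, so $D(S)\ge2\pi$.

### Type $B_2$

Here $m=1$, $\mathfrak g^\natural=\mathfrak{sl}_2$, and $\mathfrak g_1$ is its standard module. Take a standard triple $A,T,B$ with $[A,B]=T$. Take a weight basis $P,Q$ of $\mathfrak g_1$ with $[A,Q]=P$ and $[B,P]=Q$. Write $\hat\xi=\langle x',\xi\rangle$.

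The entry $z=S(P,Q)$ is a nonzero constant times the $\mathfrak g_{-2}$-coordinate of $x'$, plus a function of the other coordinates. So we may use $z$ in place of that coordinate. The Pfaffians on $(A,B,P,Q)$, $(T,A,B,P)$ and $(T,A,B,Q)$ are
$$\Pi_1=\hat Tz+\hat P\hat Q,\qquad\Pi_2=2\hat A\hat Q+\hat P\hat T,\qquad\Pi_3=2\hat B\hat P-\hat Q\hat T.$$
Hence
$$\vartheta\doteq d\log a\wedge d\log\hat T\wedge d\log\hat P\wedge d\log\hat Q\wedge d\Pi_1\wedge d\Pi_2\wedge d\Pi_3.$$
So $\ell(\vartheta)\le3\pi$, and (11) gives $v\le4c+\frac32(\delta-4c)=\frac32\delta-2c$.

### Type $A_3$

We first show that
$$\ell(S(\xi,\eta))\le\ell(\langle x',\eta\rangle)\qquad(\xi,\eta\in\mathfrak g^\natural\oplus\mathfrak g_1).\tag{12}$$
The vector fields of the $G$-action are regular on $Y$ and tangent to $E$. Their $\mathcal O$-linear combinations therefore do not increase $\ell$. One such combination is the derivation $\partial$ with $\partial x=[\operatorname{Ad}(u)\tilde\xi,x]$. Since $\tilde\xi$ is $\omega_{x'}$-orthogonal to $\Bbbk\theta^\vee\oplus\mathfrak g_{-1}$, we have $[\tilde\xi,x']\in\Sigma$. Thus $\partial u=0$ and $\partial x'=[\tilde\xi,x']$. It follows that $\partial\langle x',\eta\rangle=-S(\xi,\eta)$, which proves (12).

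Use the trace form and blocks of sizes $1,2,1$. Up to adding a scalar matrix,
$$x'=\begin{pmatrix}0&0&a\\ q&X+\tau&0\\ w&p&0\end{pmatrix},$$
where $X\in\mathfrak{sl}_2$, $\tau$ is a scalar, $q$ is a column and $p$ is a row. Identify $\mathfrak g^\natural$ with the middle $\mathfrak{gl}_2$. A basis of $\mathfrak g_1$ is $P_i=E_{1,i+1}$, $Q_i=E_{i+1,4}$, for $i=1,2$.

Modulo $\mathfrak g_{-2}$, the correction of $P_i$ is $P_i+a^{-1}\sum_k(X+\tau)_{ik}E_{4,k+1}$. For $A,A'\in\mathfrak{gl}_2$ this gives
$$S(A,A')=\operatorname{tr}(X[A,A']),\qquad S(A,P_i)=-(Aq)_i,\qquad S(A,Q_i)=(pA)_i,$$
$$S(P_1,P_2)=S(Q_1,Q_2)=0,\qquad S(P_i,Q_k)=M_{ik},$$
where
$$M=w-\frac{(X+\tau)^2}a=z+\varepsilon X,\qquad z=w-\frac{\tau^2-\det X}a,\qquad\varepsilon=-\frac{2\tau}a.$$

Put $\gamma=\ell(X)$ and $\mu=\ell(q)$. Twisting $Y$ by the diagram automorphism exchanges $\ell(p)$ and $\ell(q)$, so we may assume $\ell(p)\le\mu$. By (12), $\ell(M)\le\mu\le\gamma$. By $(*)$, $\ell(X_{12})=\gamma$ and $\ell(q_1)=\mu$. Since $M_{12}=\varepsilon X_{12}$, we get $\ell(\varepsilon)\le\mu-\gamma$.

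Conjugate in the middle block by the lower unitriangular matrix with entry $u'=X_{11}/X_{12}\in\mathcal O$. Keep the names $X,p,q$ for the results. All the estimates above remain valid, and now
$$X=\begin{pmatrix}0&X_+\\X_-&0\end{pmatrix}.$$
The former volume form in $X$ becomes $\pm X_+\,du'\wedge dX_+\wedge dX_-$.

Take the $\mathcal O$-basis $E_{21}$, $T=\operatorname{diag}(1,-1)$, $I$, $J=X/X_+$ of $\mathfrak{gl}_2(\mathcal O)$. We have $S(E_{21},T)=2X_+$, while $I$ and $J$ are $S$-orthogonal to $\mathfrak{gl}_2$. Consider the Pfaffians on $(\mathfrak{gl}_2,P_1,P_2)$, on $(\mathfrak{gl}_2,P_1,Q_2)$, and on $(E_{21},T,I,P_1,P_2,Q_2)$. They are
$$\Pi_1\doteq X_-q_1^2-X_+q_2^2,\qquad\Pi_2\doteq X_+(q_1p_1-q_2p_2),$$
$$\Pi_3\doteq X_+q_1z+(\text{terms without }z).$$
Their Jacobian with respect to $(X_-,p_1,z)$ is $\doteq X_+^2q_1^4$. Consequently
$$\vartheta\doteq\frac a{X_+q_1^4}\,d\log a\wedge d\varepsilon\wedge du'\wedge dX_+\wedge dp_2\wedge dq_1\wedge dq_2\wedge d\Pi_1\wedge d\Pi_2\wedge d\Pi_3.$$
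It follows that
$$\ell(\vartheta)\le(c-\gamma-4\mu)+(\mu-\gamma)+\gamma+3\mu+3\pi=c-\gamma+3\pi.$$
All entries of $S$ have $\ell\le\gamma$, so $\pi\le3\gamma$. Hence $\ell(\vartheta)\le c+\frac83\pi$. By (11) with $m=2$,
$$v\le7c+\tfrac43(\delta-6c)=\tfrac43\delta-c.$$
This completes the proof of Theorem 4. ∎

## 6. Groups over finite fields

From now on $s>0$ is real and $\sigma=1+s/2$. Implied constants do not depend on $p$ or $q$.

### 6.1. Simple groups

Let $G$ be simply connected and absolutely almost simple of type $\Phi$ over $\mathbb F_q$, with $q\ge5$. We use two standard facts.

- The irreducible characters of $G(\mathbb F_q)$ fall into $O(1)$ classes, each attached to a Levi subsystem $\Psi\subset\Phi$. If $\Psi$ has corank $j$, its class has $O(q^j)$ members, all of degree $\gg q^{|\Phi\setminus\Psi|/2}$. This follows from Lusztig's Jordan decomposition [DM, Chapter 13], taking $\Psi$ dual to the Levi subsystem spanned by the roots of the centralizer of the semisimple parameter.
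- Nontrivial irreducible characters have degree $\gg q^r$ [LS].

By (3), the first fact gives
$$\zeta_{G(\mathbb F_q)}(s)\ll\max(1,q^{r-s\kappa}).\tag{13}$$

For the Chevalley group $G$, let $\alpha^{\rm fin}_\Phi$ be the abscissa of convergence of $\sum_p(\zeta_{G(\mathbb F_p)}(s)-1)$. Then
$$\frac{r+1}\kappa\le\alpha_\Phi^{\rm fin}\le\max\Big(\frac1r,\ \max_{\Psi\ne\Phi}\frac{2(j+1)}{|\Phi\setminus\Psi|}\Big)\le\frac4h.\tag{14}$$
The upper bounds follow from the two facts, (3), and $h\le4r$. For the lower bound, $G(\mathbb F_p)$ has at least $p^r$ conjugacy classes and order at most $p^{r+2\kappa}$. So it has $\gg p^r$ irreducible characters of degree $\ll p^\kappa$.

For $B_2$, the pairs $(j,|\Phi\setminus\Psi|)$ are $(1,6)$ and $(2,8)$. For $A_3$ they are $(1,6)$, $(1,8)$, $(2,10)$ and $(3,12)$. Therefore
$$\alpha_{B_2}^{\rm fin}=3/4,\qquad\alpha_{A_3}^{\rm fin}=2/3.\tag{15}$$

### 6.2. Comparison with coadjoint orbits

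For a linear form $\eta$ on a Lie algebra, let $\operatorname{rk}\eta$ be the rank of the alternating form $\eta([\,,])$. The induction below is the usual Clifford-theoretic one, as in [AKOV3, Ha].

**Lemma 7.** Fix a smooth closed subgroup scheme of some $\mathrm{GL}_n$ over $\mathbb Z$. For $p$ large, let $H$ be its fiber over $\mathbb F_p$ and $U$ the unipotent radical of $H$. Then
$$\sum_{\substack{\tau\in\operatorname{Irr}H(\mathbb F_p)\\ \tau\text{ nontrivial on }U(\mathbb F_p)}}(\dim\tau)^{-s}\ \ll\sum_{\substack{\eta\in\mathfrak h^*(\mathbb F_p)\\ \eta|_{\mathfrak u}\ne0}}p^{-\sigma\operatorname{rk}\eta}.$$

*Proof.* **Uniformity in $p$.** All groups below arise from $H$ by boundedly many operations of taking unipotent radicals, stabilizers of linear forms, and products with normal subgroups. They are therefore fibers of finitely many families over schemes of finite type over $\mathbb Z$. By spreading out from characteristic zero and noetherian induction, for large $p$ they are smooth, have boundedly many components, and have Levi decompositions over $\mathbb F_p$. The unipotent ones are connected and are the exponentials of their Lie algebras. Each group has $\asymp p^{\dim}$ rational points.

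By Kirillov's orbit method, each $\xi\in\mathfrak u^*(\mathbb F_p)$ determines an irreducible representation $\chi_\xi$ of $U(\mathbb F_p)$. This gives a bijection from coadjoint orbits to irreducible representations, and
$$(\dim\chi_\xi)^2=|U(\mathbb F_p)\xi|=p^{\operatorname{rk}\xi}.$$
Put
$$A(H,\xi)=\sum_{\tau\text{ over }\chi_\xi}(\dim\tau)^{-s},\qquad B(H,\xi)=\sum_{\eta|_{\mathfrak u}\in H(\mathbb F_p)\xi}p^{-\sigma\operatorname{rk}\eta}.$$
We prove $A(H,\xi)\ll B(H,\xi)$, uniformly in $\xi$, by induction on $\dim H$. Summing over the nonzero $H(\mathbb F_p)$-orbits of $\xi$ then proves the lemma.

**Passing to the inertia group.** Let $H'=UH_\xi$, where $H_\xi$ is the stabilizer of $\xi$, and let $k$ be the codimension of $H'$. By Lang's theorem, $H'(\mathbb F_p)$ is the inertia group of $\chi_\xi$. Let $A',B'$ be the above sums formed with $H'$ and the same $U$ and $\xi$. Clifford theory gives $A(H,\xi)\asymp p^{-sk}A'$.

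Suppose $\eta$ extends $\xi$. Then $\mathfrak h'=\mathfrak u+\mathfrak u^\perp$ with respect to $\eta([\,,])$, so $\mathfrak h'$ contains its own orthogonal complement. Hence $\operatorname{rk}\eta=\operatorname{rk}(\eta|_{\mathfrak h'})+2k$. Each form on $\mathfrak h'$ has $p^k$ extensions to $\mathfrak h$, and $|H(\mathbb F_p)\xi|\asymp p^k|U(\mathbb F_p)\xi|$. Therefore
$$B(H,\xi)\asymp p^{2k-2\sigma k}B'=p^{-sk}B'.$$
It remains to show $A'\ll B'$.

**The case $k>0$.** Let $U'\supset U$ be the unipotent radical of $H'$. Consider the $H'(\mathbb F_p)$-orbits of forms $\xi'$ on $\mathfrak u'$ whose restriction to $\mathfrak u$ lies in $U(\mathbb F_p)\xi$. By Kirillov's character formula, $A'$ is the sum of the $A(H',\xi')$ over these orbits. Likewise $B'$ is the sum of the $B(H',\xi')$. The induction hypothesis applies.

**The case $k=0$.** Now $R=H'/U$ has reductive identity component. Let $z$ be the dimension of the center of that component, and let $R_i$ be the simply connected covers of its $\mathbb F_p$-simple factors. Let $r_i$ and $\kappa_i$ be the absolute rank and the number of positive roots of $R_i$.

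The representations over $\chi_\xi$ correspond to the irreducible projective representations of $R(\mathbb F_p)$ with a fixed cocycle, with dimensions multiplied by $\dim\chi_\xi$. For large $p$, the group $\prod R_i(\mathbb F_p)$ has trivial Schur multiplier [St]. Its image in $R(\mathbb F_p)$ has index $\ll p^z$. Frobenius reciprocity and (13) give
$$A'\ll(\dim\chi_\xi)^{-s}\,p^z\prod_i\max(1,p^{r_i-s\kappa_i}).$$

A Levi subgroup of $H_\xi$ gives a decomposition $\mathfrak h'=\mathfrak r\oplus\mathfrak u$ with $\mathfrak r\cong\operatorname{Lie}R$ and $\xi([\mathfrak r,\mathfrak u])=0$. Thus $\operatorname{rk}\eta=\operatorname{rk}\xi+\operatorname{rk}(\eta|_{\mathfrak r})$ for every extension $\eta$ of $\xi$, and
$$B'=(\dim\chi_\xi)^{-s}\,p^z\prod_i\sum_{\eta\in\mathfrak r_i^*(\mathbb F_p)}p^{-\sigma\operatorname{rk}\eta}.$$
The $i$th sum is at least $1$. It is also at least $p^{r_i+2\kappa_i-2\sigma\kappa_i}=p^{r_i-s\kappa_i}$, since $\operatorname{rk}\eta\le2\kappa_i$. So $A'\ll B'$. ∎

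## 7. From pole orders to representations

Let $G$ be absolutely almost simple over $\mathbb Q$ or over a $p$-adic field. Equivariant resolution of singularities gives a compactification $Y$ as in §2, defined over the ground field, with two further properties. The boundary is a divisor with simple normal crossings, and the map $x\mapsto[1:\text{minors of }\operatorname{ad}x]$ extends to a morphism on $Y$. Put
$$\beta_0=\max_E\frac{2v}{\delta}-2,\qquad\beta=\max_E\frac{2(v+1)}{\delta}-2,$$
where $E$ runs over the finitely many geometric components of the boundary.

Over a local field $F$, let $\mathcal H(x)\geq1$ be the largest absolute value of a minor of $\operatorname{ad}x$, including the empty minor. Near a point of $Y(F)$, let $t_i=0$ define the boundary components through that point. Up to bounded factors,
$$\mathcal H(x)^{-\sigma}|dx|=\prod_i|t_i|^{\sigma\delta_i-v_i-1}\,|dt|.\tag{16}$$

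**Proposition 8.** If $F$ is $p$-adic and $K\subset G(F)$ is compact open, then $\alpha(K)\le\max(0,\beta_0)$.

*Proof.* The exponent is a commensurability invariant [LM, Lemma 2.2]. So we may take $K=\exp L$ for a sufficiently small open Lie lattice $L$. The orbit method [J; AKOV1, §3] gives
$$\zeta_{\exp L}(s)=\sum_{\chi\in\widehat L}[L:\operatorname{rad}\chi]^{-\sigma},\tag{17}$$
where $\operatorname{rad}\chi=\{\xi\in L:\chi([\xi,L])=1\}$. The Killing form identifies the Pontryagin dual $\widehat L$ with $\mathfrak g(F)$ modulo a lattice. The index in (17) is then $\mathcal H(x)$ up to bounded factors. So (17) converges if $\int_{\mathfrak g(F)}\mathcal H^{-\sigma}|dx|$ does. By (16) and compactness of $Y(F)$, this holds for $s>\beta_0$. ∎

**Proposition 9.** For the simply connected Chevalley group $G$ over $\mathbb Q$,
$$\alpha_\Phi^{\rm fin}\le\alpha_\Phi\le\max(\beta,\alpha_\Phi^{\rm fin}).$$

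*Proof.* The first inequality follows from (1). Fix $s>\max(\beta,\alpha_\Phi^{\rm fin})$. Every $\zeta_{G(\mathbb Z_p)}(s)$ is finite by Proposition 8. By (1), it suffices to show that $\zeta_{G(\mathbb Z_p)}(s)-\zeta_{G(\mathbb F_p)}(s)$ is summable over large $p$.

**A uniform integral estimate.** Choose $\sigma'$ with $1+\beta/2<\sigma'<\sigma$. Let $F$ be $\mathbb Q_p$ or $\mathbb F_p((t))$, with ring of integers $O$, and give $\mathfrak g(O)$ volume one.

For large $p$, the variety $Y$, its boundary and the above morphism have good reduction. Then (16) is an exact equality on each residue disc. With $\sigma'$ in place of $\sigma$, all its exponents are at least some fixed $\epsilon>0$. There are $O(p^{N-1})$ residue discs meeting the boundary, and each contributes at most $p^{-N-\epsilon}$. Hence
$$\int_{\mathfrak g(F)\setminus\mathfrak g(O)}\mathcal H^{-\sigma'}|dx|\ll p^{-1-\epsilon}.\tag{18}$$

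**Representations of large level.** Let $L=\mathfrak g(\mathbb Z_p)$. For large $p$, the principal congruence subgroups are $K_m=\exp(p^mL)$, and the orbit method applies to $K_1$. Let $\psi$ be a character of $\mathbb Q_p$ with kernel $\mathbb Z_p$. The characters of $pL$ are $\psi(p^{-2}\langle x,\cdot\rangle)$ with $x\in\mathfrak g(\mathbb Q_p)/pL$. The radical of such a character has index exactly $\mathcal H(x)$. The associated representation is nontrivial on $K_m$ exactly when $\|x\|>p^{m-2}$.

At most $|G(\mathbb F_p)|\le p^N$ irreducible representations of $G(\mathbb Z_p)$ lie over a given one of $K_1$, and none has smaller dimension. Also $\mathcal H(x)\ge\|x\|$ for large $p$. So for $m\geq2$, (18) gives
$$\zeta_{G(\mathbb Z_p)}(s)-\zeta_{G(\mathbb Z/p^m)}(s)\le p^{2N}\int_{\|x\|>p^{m-2}}\mathcal H^{-\sigma}|dx|\ll p^{2N-(m-2)(\sigma-\sigma')}.$$
Fix $m$, independent of $p$, so large that this is $O(p^{-2})$.

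**Representations of bounded level.** Hadas [Ha, Theorem 1.1.1] proved the following. For a smooth linear group scheme $G$ over $\mathbb Z$, a fixed $m$, and all large $p$, the groups $G(\mathbb Z/p^m)$ and $G(\mathbb F_p[t]/t^m)$ have the same irreducible character degrees, with multiplicities.

Apply Lemma 7 to the group scheme $R\mapsto G(R[t]/t^m)$. Its unipotent radical is the kernel of the map to $G$. The residue pairing identifies the dual of its Lie algebra with $t^{-m}\mathfrak g(O)/\mathfrak g(O)$, where $O=\mathbb F_p[[t]]$. Under this identification $p^{\operatorname{rk}\eta}=\mathcal H(x)$. By (18),
$$\zeta_{G(\mathbb Z/p^m)}(s)-\zeta_{G(\mathbb F_p)}(s)\ll p^{-1-\epsilon}.$$
Both contributions are summable over $p$. ∎

## 8. Proofs of the main results

**Proof of Theorem 1.** (b) In type $B_2$ we have $c\ge1$, and $\delta\le8c$ by (2). Theorem 4(iii) gives
$$v+1\le\tfrac32\delta-c\le\tfrac{11}8\delta,$$
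so $\beta\le3/4$. In type $A_3$ it gives $v+1\le\frac43\delta$, so $\beta\le2/3$. Now apply Proposition 9 and (15).

(c) A divisor with $c=1$ contributes at most $4/n$ to $\beta$, by Theorem 4(iv). Also $\alpha_\Phi^{\rm fin}\le4/n$ by (14). If $c\ge2$, then $\delta\ge4(n-1)$ by (2), and Theorem 4(ii) gives
$$\frac{2(v+1)}\delta-2\le\frac12+\frac1n+\frac1{2n-2}.$$
For $n\ge5$ the right side is at least $4/n$. Proposition 9 proves (c).

(a) Type $B_2$ and the types $A_r$ with $r\ge3$ are covered by (b) and (c). In the remaining types $h\ge6$. So $\alpha_\Phi^{\rm fin}$ and the contributions of the divisors with $c=1$ are at most $4/h<1$. For $c\ge2$, Theorem 4(i) gives $v+1\le\frac32\delta-\frac13$. There are only finitely many boundary divisors, so $\beta<1$. Proposition 9 gives $\alpha_\Phi<1$. ∎

**Proof of Corollary 2.** We have $G_{\mathbb Q}=\operatorname{Res}_{k/\mathbb Q}G'$, where $k$ is a number field and $G'$ is absolutely almost simple of $k$-rank at least two. The group $G(\mathbb Z)$ is commensurable with $G'(O_k)$, whose congruence kernel is finite [R]. The type of $G'$ is not $A_1$. If it is $A_2$, apply [AKOV2, Corollary B]. Otherwise apply Theorem 1(a). Both bounds are commensurability invariants by [LM, Lemma 2.2]. ∎

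**Proof of Theorem 3.** Theorem 4 gives $\beta_0<1$ for $\Phi\ne A_1$, and $\beta_0\le\frac12+\frac1n$ in type $A_{n-1}$. In types $B_2$ and $A_3$, Theorem 4(iii) and (2) give $v\le\frac54\delta$, so $\beta_0\le\frac12$. Apply Proposition 8. The matching lower bound $\alpha(K)\ge2/h=1/2$ in these two types is [LL, Proposition 6.6]. ∎
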